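\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pdiv}{\mathbb{P}\,\mathrm{div}\,}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\RE}{\mathrm{Re}\,}
\newcommand{\IM}{\mathrm{Im}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill$\Box$\vspace{1ex}}

\begin{document}

\title{Exchange of stability at the onset of time-periodic viscous incompressible flow past a body.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Navier-Stokes system for the flow past a three-dimensional body, near a Reynolds number of arbitrary size at which two simple eigenvalues of the linearization reach the imaginary axis. It is shown that the sign of the Landau coefficient decides the local dynamics, although there is no spectral gap. In the supercritical case the bifurcating periodic flow is orbitally asymptotically stable. Every solution starting in a fixed neighbourhood of the steady flow converges to one of these two flows, and the periodic one is selected by an open dense set of data. In the subcritical case the periodic flow is unstable. This supplies the stability part of the Hopf bifurcation theorems of Sazonov and Galdi.
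\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^3$ be an exterior domain with smooth boundary. We think of its complement as a body towed at constant velocity through a viscous incompressible fluid. Seen from the body, the velocity $v$ and the pressure $\pi$ of the fluid satisfy
\begin{equation}\label{NS}
\partial_tv-\Delta v+\tau\,\partial_1v+(v\cdot\nabla)v+\nabla\pi=0,\qquad \mathrm{div}\,v=0\qquad\mbox{in }\Omega,
\end{equation}
\begin{equation}\label{BC}
v=-\tau\,e_1+v_*\quad\mbox{on }\partial\Omega,\qquad v(x,t)\to0\quad\mbox{for }|x|\to\infty .
\end{equation}
Here $\tau>0$ is the Reynolds number and $e_1=(1,0,0)$. The field $v_*$ does not depend on time. It vanishes for a body that only translates, and it is a rigid rotation for a body of revolution spinning about its direction of motion.

When $\tau$ is increased, a steady solution $U_\tau$ is observed to give way to periodic vortex shedding. Landau \cite{La} explained this by a pair of eigenvalues $\lambda(\tau),\overline{\lambda(\tau)}$ of the linearization which cross the imaginary axis at some value $\tau_0$. He proposed that the modulus $\rho$ of the amplitude of the critical mode obeys
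\begin{equation}\label{Landau}
\rho'\approx\mu\,\rho-c\,\rho^3,\qquad \mu=\RE\lambda(\tau).
\end{equation}
If $c>0$ and $\mu>0$, small disturbances should therefore grow into an oscillation of amplitude $(\mu/c)^{1/2}$, which takes over the stability of the steady flow. In bounded domains this is a classical theorem (\cite{Yu}, \cite{Io}, \cite{JS}). For the flow past a body, however, the essential spectrum of the linearization fills a parabolic region with vertex at the origin \cite{FN}. No centre manifold theorem applies. Moreover the essential spectrum reaches the neutral Floquet exponent of a periodic solution, and near the bifurcation it comes arbitrarily close to the exponent that should decide stability.

The literature answers two parts of the question. The first is existence of the periodic flow. After early work by Babenko \cite{Ba}, bifurcation theorems were given by Sazonov \cite{Sa1} and Galdi \cite{Ga2}; see also \cite{Ga3} for plane flow and \cite{MSU} for a problem in $\R^3$. The second is stability away from the bifurcation point. A steady flow is stable if suitable conditions exclude eigenvalues from the closed right half-plane (\cite{Sa2}, \cite{DN}, \cite{Ne}), and the linearization method for periodic flows is studied in \cite{Sa3}. Exchange of stability without a spectral gap was proved for a reaction-diffusion model by Brand, Kunze, Schneider and Seelbach \cite{BKSS}, and spectrally stable periodic viscous shocks are treated in \cite{BSZ}. To our knowledge it has remained open whether the periodic solutions bifurcating in (\ref{NS}), (\ref{BC}) are stable, and what becomes of a disturbance of the unstable steady flow.

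In this article we settle both questions under the usual spectral assumptions, for any body and any size of $\tau_0$. Suppose $c>0$. We find a ball of initial disturbances, independent of $\tau$, in which the long-time behaviour is the one predicted by (\ref{Landau}). For $\mu\le0$ all these disturbances die out. For $\mu>0$ each of them dies out or converges to the periodic orbit. The orbit is stable, and it attracts an open dense subset of the ball (Theorem \ref{super}). If $c<0$, the periodic orbit is unstable (Theorem \ref{sub}).

Our starting point is an idea from the work of Deuring, Kra\v cmar and Ne\v casov\'a \cite{DKN} on steady flow around a rotating body. They write the fundamental solution as an integral over time. The column not affected by the rotation is a column of the Oseen tensor. The other columns carry an oscillating factor, and pairing consecutive half-periods shows that they decay faster. We use this dichotomy with the phase of the vortex shedding in the role of the angle of rotation.

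The difficulty it resolves is the following. The phase of a perturbed oscillation drifts, and no bound on the drift is available. The drift enters the equations as a force proportional to the time derivative of the periodic flow. A force that decays as slowly as a wake could not be controlled uniformly in time. But the wake belongs to the time average, which does not depend on the phase. All other harmonics decay so much faster that they are themselves admissible forces (Lemma \ref{pair}, Corollary \ref{osc}). The time average does depend on the amplitude. This produces a memory term, which is small because the amplitude is bounded and varies slowly. The outcome is a version of (\ref{Landau}) whose error is small compared with the distance of $\rho$ from either equilibrium (Theorem \ref{amp}).

The separate treatment of the average and the oscillating part of a periodic flow is also central in the work of Galdi and Kyed \cite{Ga2}, \cite{GK}. We further use the weak-$L^3$ method of Yamazaki \cite{Ya}. Our reduction of the linear problem to an invertible convolution equation is in the spirit of Sazonov's work \cite{Sa2}. For stability and attainability at small Reynolds number, the reader may consult \cite{HM}, \cite{As} and the references there.

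\section{Notation. The Oseen semigroup. Auxiliary results.}

All function spaces are taken over $\Omega$, and are complexified when necessary. We write $\|\;\|_q$ and $\|\;\|_{q,r}$ for the norms of $L^q$ and of the Lorentz space $L^{q,r}$, and $\langle u,\psi\rangle:=\int_\Omega u\cdot\psi\,dx$, without complex conjugation. The completions of the solenoidal test fields $C^\infty_{0,\sigma}$ with respect to $\|u\|_q$ and $\|\nabla u\|_2$ are denoted by $L^q_\sigma$ and $D^{1,2}_{0,\sigma}$. The Helmholtz projection is $\PP$. Put
\[
X:=L^4_\sigma\cap L^{3,\infty},\qquad X_0:=L^4_\sigma\cap L^3,\qquad Y:=L^{3/2,\infty}\cap L^2,
\]
each with the sum of the two norms. The space $Y$ will contain vector or matrix fields. We have $X_0\subset X$ and $\|u\otimes w\|_Y\le C\|u\|_X\|w\|_X$.

The number $\tau$ ranges over a compact interval $J\subset(0,\infty)$ with $\tau_0$ in its interior. We shall shrink $J$ finitely many times. The letters $C$ and $c_1$ denote large and small positive constants that do not depend on $\tau\in J$.

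The Oseen operator $A=A_\tau:=\PP(-\Delta+\tau\partial_1)$ has domain $D_q:=W^{2,q}\cap W^{1,q}_0\cap L^q_\sigma$ in $L^q_\sigma$. Its transpose is $A^t=A_{-\tau}$. The complex interpolation space $[L^q_\sigma,D_q]_{1/2}$ equals $W^{1,q}_0\cap L^q_\sigma$ for $1<q<\infty$ (\cite{GS}, \cite{BM}). We rely on the following three theorems.

\begin{theorem}[\cite{KS}, \cite{Hi}]\label{semi}
The operator $-A$ generates an analytic semigroup in $L^q_\sigma$, $1<q<\infty$. Put $\alpha:=\frac32(\frac1q-\frac1r)$. Then, for $t>0$,
\[
\|e^{-tA}u\|_r\le Ct^{-\alpha}\|u\|_q\quad(1<q\le r<\infty),
\]
\[
\|\nabla e^{-tA}u\|_r\le Ct^{-\alpha-1/2}\|u\|_q\quad(1<q\le r\le3).
\]
Moreover $\|\nabla e^{-tA}u\|_{3,1}\le Ct^{-1}\|u\|_{3/2,1}$ and $\int_0^\infty\|\nabla e^{-tA}u\|_{3,1}\,dt\le C\|u\|_{3/2,1}$. The same statements hold for $A^t$.
\end{theorem}

\begin{theorem}[\mbox{\cite[Section VII.7]{Ga1}}]\label{steady}
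Let $F\in L^{12/7}\cap L^2$, and let $w\in D^{1,2}_{0,\sigma}$ be a weak solution of $-\Delta w+\tau\partial_1w+\nabla\pi=\mathrm{div}\,F$. Then $w\in L^3$.
\end{theorem}

\begin{theorem}[Paley-Wiener; \mbox{\cite[Section 0]{Pr}}]\label{PW}
Let $E$ be a Banach space and let $K\in L^1(0,\infty;\mathcal B(E))$, with Laplace transform $\widehat K$. If $1+\widehat K(z)$ is invertible for all $z$ with $\RE z\ge0$, there is $\Gamma\in L^1(0,\infty;\mathcal B(E))$ with $\Gamma+K+K*\Gamma=\Gamma+K+\Gamma*K=0$.
\end{theorem}

Differential equations will be understood in the dual $\DD'$ of $\DD:=D_{4/3}$. Since $\DD\subset W^{1,2}$, the operators $A:L^4_\sigma\to\DD'$ and $\Pdiv:L^2\to\DD'$ are defined by transposition and are bounded. Put $Z(t):=e^{-tA}\Pdiv$. If $F$ is continuous with values in $L^2$, a function $w\in C([0,T);L^4_\sigma)$ solves $w'+Aw=\Pdiv F$ if and only if $w=e^{-tA}w(0)+Z*F$.

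\begin{corollary}\label{Z}
For $t>0$ and $2\le q\le4$,
\begin{equation}\label{Z1}
\|Z(t)F\|_q\le Ct^{-5/4+3/(2q)}\|F\|_2,\qquad \|Z(t)F\|_{3,\infty}+t^{1/8}\|Z(t)F\|_4\le Ct^{-1}\|F\|_Y .
\end{equation}
The function $Z$ belongs to $L^1(0,\infty;\mathcal B(Y,L^4_\sigma))$, and depends continuously on $\tau$ in this space. For bounded measurable $F:(0,\infty)\to Y$,
\begin{equation}\label{Z2}
\Big\|\int_0^\infty Z(t)F(t)\,dt\Big\|_X\le C\sup_t\|F(t)\|_Y .
\end{equation}
If $\RE z\ge0$ and $F\in Y$, then $w:=\widehat Z(z)F$ solves $(z+A)w=\Pdiv F$ and belongs to $D^{1,2}_{0,\sigma}$, with $\|\nabla w\|_2\le\|F\|_2$. In addition $\widehat Z(0)F\in X_0$.
\end{corollary}

\pf The estimates follow from Theorem \ref{semi} by duality. For the $L^4$-norm in the second estimate of (\ref{Z1}), write $Z(t)=e^{-tA/2}Z(t/2)$ and use the bound $Ct^{-1/8}$ for the semigroup from $L^{3,\infty}$ to $L^4$, obtained by interpolation. Thus $\|Z(t)\|_{Y\to L^4}\le C\min\{t^{-7/8},t^{-9/8}\}$. The identity
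\[
Z_\tau(t)F-Z_{\tau'}(t)F=(\tau'-\tau)\int_0^tZ_\tau(t-s)\big(Z_{\tau'}(s)F\otimes e_1\big)\,ds
\]
and (\ref{Z1}) give continuity in $\tau$ for fixed $t$, hence in $L^1$ by dominated convergence. For $\RE z>0$ the bound on $\nabla w$ is the energy estimate for the resolvent equation. It extends to $\RE z=0$ by continuity of $\widehat Z$. The last claim follows from Theorem \ref{steady}. \eop

In general the field $\widehat Z(0)F$ contains a wake and does not lie in $Y$. The next lemma shows that an oscillating factor in the time integral changes this. Its first assertion is known \cite{KS}. We derive it by the pairing of half-periods from \cite{DKN}.

\begin{lemma}\label{pair}
Let $s_0>0$ and $q\in\{4/3,\,2\}$. For real $s$ with $|s|\ge s_0$, the operator $is+A$ has an inverse $L^q_\sigma\to D_q$ of norm at most $C(s_0)$. Moreover
\begin{equation}\label{gain}
\|\widehat Z(is)F\|_Y+\|\nabla\widehat Z(is)F\|_Y\le C(s_0)\,\|F\|_Y .
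\end{equation}
\end{lemma}

\pf Operator norms are taken in $L^q_\sigma$. For $w\in D_q$ we have $Ae^{-A}w=-Z(1)\nabla w+\tau e^{-A}\PP\partial_1w$, and $Z(1)$ is bounded in $L^q$ by analyticity and duality. Taking $w=e^{-(t-1)A}u$, we get $\|Ae^{-tA}\|\le Ct^{-1/2}$ for $t\ge2$. Hence $\|A^3e^{-tA}\|\le Ct^{-3/2}$ for $t\ge6$.

Put $h:=\pi/|s|$ and $E:=1-e^{-hA}=\int_0^hAe^{-tA}\,dt$. It follows that $\int_0^\infty\|E^3e^{-tA}\|\,dt\le C(s_0)$. Let $z=a+is$ with $a>0$. Then $e^{zh}=-e^{ah}$, so shifting the integral $(z+A)^{-1}=\int_0^\infty e^{-zt}e^{-tA}\,dt$ by the half-period $h$ yields
\[
(1+e^{ah})\,(z+A)^{-1}=(z+A)^{-1}E+e^{ah}\int_0^he^{-zt}e^{-tA}\,dt .
\]
Three applications of this identity give $\|(z+A)^{-1}\|\le C(s_0)+\|(z+A)^{-1}E^3\|\le C(s_0)$, uniformly in $a$. Thus $is+A$ is invertible, with the same bound. For large $|s|$, analyticity gives the better bound $C/|s|$. The first assertion now follows from $A(is+A)^{-1}=1-is(is+A)^{-1}$.

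The transposed operator is then invertible in $L^{q'}_\sigma$ with the same bounds. So $(is+A)^{-1}$ also maps $(D_{q'})'$ boundedly into $L^q_\sigma$. By complex interpolation it maps $(W^{1,q'}_0\cap L^{q'}_\sigma)'$ into $W^{1,q}$, that is, $\|(is+A)^{-1}\Pdiv F\|_{W^{1,q}}\le C(s_0)\|F\|_q$. Real interpolation between $q=4/3$ and $q=2$ gives (\ref{gain}), because $\widehat Z(is)=(is+A)^{-1}\Pdiv$ on $Y$. \eop

\section{Statement of the main results.}

Our first assumption provides the basic flow.

\medskip\noindent{\bf (H1)} {\it For $\tau\in J$, $U_\tau$ is a steady solution of (\ref{NS}), (\ref{BC}), and the map $\tau\mapsto U_\tau\in L^{12/5}\cap W^{1,4}$ is continuous.}

\medskip\noindent
Steady solutions with finite Dirichlet integral and smooth data have this integrability \cite[Chapter X]{Ga1}. Put
\[
Bu:=U_\tau\otimes u+u\otimes U_\tau,\qquad \LL u:=Au+\Pdiv Bu,\qquad N(u,w):=-\tfrac12\,\Pdiv(u\otimes w+w\otimes u).
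\]
By H\"older's inequality $B$ is bounded from $L^4$ to $Y$. The disturbance $u=v-U_\tau$ solves
\begin{equation}\label{eq}
u'+\LL u=N(u,u),\qquad u(0)=u_0 .
\end{equation}
For real $u_0\in X_0$, the contraction principle and the first estimate in (\ref{Z1}) provide a unique maximal solution $u\in C([0,T);X_0)$. It is global if $\|u(t)\|_4$ stays bounded. On compact time intervals it depends smoothly on $u_0$, with locally Lipschitz dependence also in the norm of $X$. The word ``solution'' refers to this class.

\medskip\noindent{\bf (H2)} {\it For $\tau=\tau_0$, the only eigenvalues of $-\LL$ in $L^2_\sigma$ with nonnegative real part are $\pm i\omega_0$, where $\omega_0>0$, and they are algebraically simple. The equation $\LL u=0$ has no nontrivial weak solution in $D^{1,2}_{0,\sigma}$.}

\medskip
The operator $\LL-A$ is relatively compact in $L^2_\sigma$, so $i\omega_0$ is an isolated eigenvalue by Lemma \ref{pair}. By perturbation theory it continues to a simple eigenvalue $\lambda=\lambda(\tau)$. We choose $\varphi,\varphi^*\in D_2$, continuous in $\tau$, with
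\[
\LL\varphi=-\lambda\varphi,\qquad \LL^t\varphi^*=-\lambda\varphi^*,\qquad\langle\varphi,\varphi^*\rangle=1,\qquad\langle\overline\varphi,\varphi^*\rangle=0 .
\]
The terms involving $U_\tau$ in these two equations lie in $L^{4/3}$. So Lemma \ref{pair} shows that $\varphi$ and $\varphi^*$ belong to $\DD$, and are continuous in $\tau$ in that space too. We may suppose $|\lambda-i\omega_0|\le\min\{\omega_0/4,\,1/2\}$, and we put $\mu:=\RE\lambda$.

For $\tau=\tau_0$, the equations $\LL\psi_0=2N(\varphi,\overline\varphi)$ and $(2i\omega_0+\LL)\psi_2=N(\varphi,\varphi)$ have unique solutions in $L^4_\sigma$, as will be seen in Section 4. The Landau coefficient is
\[
\ell:=-2\,\big\langle N(\varphi,\psi_0)+N(\overline\varphi,\psi_2),\,\varphi^*\big\rangle\qquad(\tau=\tau_0).
\]

\noindent{\bf (H3)} {\it $c:=\RE\ell\ne0$.}

\medskip
These three assumptions are in force from now on. We begin with existence and uniqueness of the periodic flow. When $\mu'(\tau_0)\neq0$, this is essentially the known bifurcation theorem (\cite{Sa1}, \cite{Ga2}).

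\begin{theorem}\label{exist}
There is $\delta>0$ with the following properties for $|\tau-\tau_0|<\delta$. If $\mu/c>0$, equation (\ref{eq}) has a solution $u_\tau$ with minimal period $2\pi/\omega_\tau$ such that
\[
\|u_\tau(t)-2\varepsilon\,\RE(e^{i\omega_\tau t}\varphi)\|_X\le C\varepsilon^2,\qquad|\omega_\tau-\IM\lambda|\le C|\mu|,
\]
where $\varepsilon=\varepsilon(\tau)>0$ and $c\,\varepsilon^2/\mu\to1$ for $\tau\to\tau_0$. Apart from $0$ and, if $\mu/c>0$, the time translates of $u_\tau$, there is no steady or periodic solution with $\sup_t\|u(t)\|_X<\delta$.
\end{theorem}

Let $\OO:=\{u_\tau(t):t\in\R\}$, and let $\dist$ denote the distance in $X$. Our principal result is

\begin{theorem}\label{super}
Let $c>0$. There are $\delta,C>0$ such that the following holds for $|\tau-\tau_0|<\delta$. For every $u_0$ in $\mathfrak B:=\{u_0\in X_0:\|u_0\|_X<\delta\}$, the solution of (\ref{eq}) is global and
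\begin{equation}\label{trap}
\sup_{t\ge0}\|u(t)\|_X^2\le C\big(\|u_0\|_X+\max\{\mu,0\}\big).
\end{equation}
\begin{enumerate}
\item[(a)] If $\mu\le0$, then $\|u(t)\|_X\to0$ for $t\to\infty$.
\item[(b)] If $\mu>0$, then either $\|u(t)\|_X\to0$, or there is a $C^1$-function $\theta$ with
\begin{equation}\label{conv}
\|u(t)-u_\tau(t+\theta(t))\|_X\to0\quad\mbox{and}\quad\theta'(t)\to0\qquad\mbox{for }t\to\infty .
\end{equation}
\item[(c)] If $\mu>0$ and $\dist(u_0,\OO)\le\varepsilon^2/C$, then (\ref{conv}) holds, and
\[
\dist(u(t),\OO)\le C\varepsilon^{-1}\dist(u_0,\OO)\qquad\mbox{for all }t\ge0 .
\]
\item[(d)] If $\mu>0$, the data for which (\ref{conv}) holds form an open dense subset of $\mathfrak B$, in the topology of $X_0$. In particular $U_\tau$ is unstable.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{sub}
Let $c<0$ and let $|\tau-\tau_0|$ be small. If $\mu\ge0$, then $U_\tau$ is unstable in the norm of $X$. If $\mu<0$, then $U_\tau$ is asymptotically stable in that norm, and $\OO$ is unstable: there are data arbitrarily close to $\OO$ for which $\sup_t\dist(u(t),\OO)\ge\varepsilon/C$.
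\end{theorem}

\begin{corollary}[exchange of stability]\label{exch}
Suppose $\mu(\tau)$ has the sign of $\tau-\tau_0$. Then small periodic flows exist on exactly one side of $\tau_0$. They are orbitally asymptotically stable if this is the side $\tau>\tau_0$, where $U_\tau$ is unstable. Otherwise they are unstable.
\end{corollary}

The ball $\mathfrak B$ contains all solenoidal fields that are small in $W^{1,2}_0$, as well as fields of infinite energy. If the body and the flows $U_\tau$ have a plane of symmetry, the proofs may be carried out in the class of symmetric fields, and (H2) is then needed only in that class. This is the relevant setting for the sphere, where computations indicate that vortex shedding sets in supercritically \cite{TLP}. As in the existence theory, (H2) and (H3) are assumptions, and we do not verify them for a particular body. We also do not claim that the phase $\theta(t)$ has a limit.

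\section{Some linear estimates.}

The projection $\Pi u:=\langle u,\varphi^*\rangle\varphi+\langle u,\overline{\varphi^*}\rangle\overline\varphi$ is defined on $\DD'$ and commutes with $\LL$. The eigenvalue equation shows that
\[
\varphi=\Pdiv\Phi,\qquad\mbox{with}\quad\Phi:=\lambda^{-1}(\nabla\varphi-\tau\,\varphi\otimes e_1-B\varphi)\in Y .
\]
We move the two critical eigenvalues to the left by setting
\[
\widetilde\LL:=\LL+\Pi=A+\Pdiv\widetilde B,\qquad\widetilde Bu:=Bu+\langle u,\varphi^*\rangle\Phi+\langle u,\overline{\varphi^*}\rangle\overline\Phi .
\]
The operator $\widetilde B:L^4_\sigma\to Y$ is bounded, and is continuous in $\tau$. In the same way we may write $(1-\Pi)N(u,w)=\Pdiv Q(u,w)$, where
\[
Q(u,w):=-\tfrac12(u\otimes w+w\otimes u)-\langle N(u,w),\varphi^*\rangle\Phi-\langle N(u,w),\overline{\varphi^*}\rangle\overline\Phi .
\]
Note that
\begin{equation}\label{bil}
\|Q(u,w)\|_Y\le C\|u\|_X\|w\|_X,\qquad|\langle N(u,w),\varphi^*\rangle|\le C\|u\|_4\|w\|_4 .
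\end{equation}

\begin{theorem}\label{lin}
After shrinking $J$, there are operators $S(t)$, uniformly bounded in $L^4_\sigma$ and tending strongly to $0$ for $t\to\infty$, and a kernel $\widetilde Z\in L^1(0,\infty;\mathcal B(Y,L^4_\sigma))$, continuous in $\tau$, with the following properties. For $w_0\in X_0$ and continuous $F:[0,\infty)\to Y$, the solution of
\[
w'+\widetilde\LL w=\Pdiv F,\qquad w(0)=w_0,
\]
is $w=S(t)w_0+\widetilde Z*F$. For every $T>0$ it satisfies
\begin{equation}\label{linsup}
\sup_{[0,T]}\|w\|_X\le C\big(\|w_0\|_X+\sup_{[0,T]}\|F\|_Y\big).
\end{equation}
If $F$ is bounded, then
\begin{equation}\label{linlim}
\limsup_{t\to\infty}\|w(t)\|_X\le C\limsup_{t\to\infty}\|F(t)\|_Y .
\end{equation}
\end{theorem}

\pf Put $K(t):=Z(t)\widetilde B$. By Corollary \ref{Z}, $K$ belongs to $L^1(0,\infty;\mathcal B(L^4_\sigma))$ and is continuous in $\tau$. The problem is equivalent to
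\begin{equation}\label{volt}
w+K*w=e^{-tA}w_0+Z*F .
\end{equation}

Let $\tau=\tau_0$ and $\RE z\ge0$. The operator $\widehat Z(z)$ maps bounded sets of $Y$ to sets that are bounded in $L^4\cap D^{1,2}_{0,\sigma}$, hence relatively compact in $L^4(\Omega\cap\{|x|<R\})$ for every $R$. The norms of $U_\tau$ in $L^{12/5}$ and $L^4$ over $\{|x|>R\}$ tend to $0$. So $\widetilde B\widehat Z(z)$ is compact in $Y$, and $\widehat K(z)^2$ is compact in $L^4_\sigma$. It therefore suffices to show that $1+\widehat K(z)$ is injective.

If $w+\widehat K(z)w=0$, then $w\in D^{1,2}_{0,\sigma}$ and $(z+\widetilde\LL)w=0$. Pairing with $\varphi^*$ gives $(z+1-i\omega_0)\langle w,\varphi^*\rangle=0$, and likewise for $\overline{\varphi^*}$. Hence $\Pi w=0$ and $(z+\LL)w=0$. If $z=0$, then $w=0$ by (H2). If $z\ne0$, then $w\in W^{1,2}$; for imaginary $z$ this is Lemma \ref{pair}. It follows that $w\in D_2$, and (H2) together with $\Pi w=0$ again gives $w=0$.

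By Theorem \ref{PW}, $1+K*{}$ is invertible in the convolution algebra, with an inverse $1+\Gamma*{}$. Invertibility in a Banach algebra is an open condition, and inversion is continuous. So $\Gamma$ exists and is continuous for $\tau$ near $\tau_0$. Put $S:=e^{-tA}+\Gamma*e^{-tA}$ and $\widetilde Z:=Z+\Gamma*Z$. Since $e^{-tA}\to0$ strongly in $L^4_\sigma$, by Theorem \ref{semi} and density, the same holds for $S(t)$. This gives the solution formula, and also (\ref{linsup}) and (\ref{linlim}) with $\|w\|_4$ on the left.

Now write $w=e^{-tA}w_0+Z*F^\sharp$ with $F^\sharp:=F-\widetilde Bw$, and note that $\|F^\sharp\|_Y\le\|F\|_Y+C\|w\|_4$. Then (\ref{linsup}) follows from (\ref{Z2}). For (\ref{linlim}), split the convolution at a fixed time $T_0$. By (\ref{Z1}) the contribution of $[0,T_0]$ tends to $0$ in $X$, and so does $e^{-tA}w_0$ because $w_0\in L^3_\sigma$. The rest is bounded by $C\sup_{t\ge T_0}\|F^\sharp\|_Y$. Let $T_0\to\infty$. \eop

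For real $s$ define $R(s):=\int_0^\infty e^{-ist}\widetilde Z(t)\,dt$.

\begin{corollary}\label{osc}
For $F\in Y$, the field $R(s)F$ is the unique solution in $L^4_\sigma$ of $(is+\widetilde\LL)w=\Pdiv F$. We have $\|R(s)F\|_X\le C\|F\|_Y$ and $R(0)F\in X_0$. If $\Pi\,\Pdiv F=0$, then $\Pi R(s)F=0$.

For $|s|\ge\omega_0/2$ we have in addition $\|R(s)F\|_2\le C\|F\|_Y$, and there is a linear operator $\Psi(s)$ in $Y$ such that
\begin{equation}\label{adm}
R(s)F=\Pdiv\Psi(s)F,\qquad\|\Psi(s)F\|_Y\le C\|F\|_Y .
\end{equation}
On this set of frequencies, $s\mapsto R(s)\in\mathcal B(Y,X)$ is continuous.
\end{corollary}

\pf Taking Laplace transforms in $\widetilde Z+K*\widetilde Z=Z$, we find that $w:=R(s)F$ satisfies $w=\widehat Z(is)(F-\widetilde Bw)$. So the equation, the bound in $X$ and the relation $R(0)F\in X_0$ follow from Corollary \ref{Z}. A solution of the homogeneous equation satisfies $e^{ist}w=S(t)w\to0$, and thus vanishes. The claim on $\Pi$ is obtained by pairing the equation with $\varphi^*$ and $\overline{\varphi^*}$.

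If $|s|\ge\omega_0/2$, then $\|w\|_Y+\|\nabla w\|_Y\le C\|F\|_Y$ by (\ref{gain}). The equation now shows that (\ref{adm}) holds with
\[
\Psi(s)F:=(is)^{-1}\big(\nabla w-\tau\,w\otimes e_1-\widetilde Bw+F\big).
\]
Finally $R(s)-R(s')=i(s'-s)R(s)\Psi(s')$ by uniqueness. \eop

Decomposing by means of $\Pi$, we see in particular that $\psi_0$ and $\psi_2$ are well defined.

\section{An amplitude equation with memory.}

We first construct a two-dimensional surface that will serve in place of a centre manifold. It is not invariant, but it contains both $0$ and the periodic orbit. Below, $D$ denotes the derivative with respect to $\zeta\in\mathbb C=\R^2$.

\begin{lemma}\label{surf}
Let $\tau\in J$ and $|\omega-\omega_0|\le\omega_0/4$. There are power series
\[
P(\zeta)=\zeta\varphi+\overline\zeta\,\overline\varphi+\sum_{j+k\ge2}P_{jk}\,\zeta^j\overline\zeta^{\,k},\qquad G(s)=\lambda-i\omega+\sum_{k\ge1}g_k\,s^k,
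\]
with $\|P_{jk}\|_X\le C^{j+k}$ and $|g_k|\le C^k$, such that for small $|\zeta|$ the field $P(\zeta)$ is real, belongs to $X_0$ and satisfies
\begin{equation}\label{Peq}
DP(\zeta)[i\omega\zeta]+\LL P=N(P,P)-g\,\varphi-\overline g\,\overline\varphi,\qquad g=g(\zeta):=\zeta\,G(|\zeta|^2).
\end{equation}
Each $g_k$ is continuous in $\omega$, and $g_1\to-\ell$ for $(\tau,\omega)\to(\tau_0,\omega_0)$. Moreover
\begin{equation}\label{split}
(1-\Pi)P(\zeta)=R(0)F_0(|\zeta|)+\Pdiv F_1(\zeta).
\end{equation}
Here $F_0$ is a power series in $|\zeta|^2$, and $F_1$ is one in $\zeta,\overline\zeta$. Both start at degree two in $\zeta$, and their coefficients obey geometric bounds in $Y$, uniformly in $\tau$ and $\omega$.
\end{lemma}

\pf Let $N_{jk}$ and $Q_{jk}$ be the coefficients of $\zeta^j\overline\zeta^{\,k}$ in $N(P,P)$ and $Q(P,P)$. They involve only coefficients of $P$ of degree less than $j+k$. With $n:=j-k$, define recursively $g_k:=\langle N_{k+1,k},\varphi^*\rangle$ and
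\[
P_{jk}:=R(n\omega)Q_{jk}+\frac{\langle N_{jk},\varphi^*\rangle}{in\omega-\lambda}\,\varphi+\frac{\langle N_{jk},\overline{\varphi^*}\rangle}{in\omega-\overline\lambda}\,\overline\varphi .
\]
The second term is omitted if $n=1$, and the third if $n=-1$. The remaining denominators have modulus at least $\omega_0/4$. By Corollary \ref{osc}, equation (\ref{Peq}) holds coefficientwise, and $P_{kj}=\overline{P_{jk}}$.

By (\ref{bil}), the numbers $a_m:=\sum_{j+k=m}\|P_{jk}\|_X$ satisfy $a_m\le C\sum_{l=1}^{m-1}a_la_{m-l}$. Comparison with the Catalan numbers gives $a_m\le C^m$, and hence the bounds on $g_k$ and $Q_{jk}$. Continuity in $\omega$ follows by induction from Corollary \ref{osc}. The fields $P_{11}$ and $P_{20}$ tend to $\psi_0$ and $\psi_2$ in $L^4$, because $\widetilde Z$ is continuous in $\tau$. Therefore $g_1=2\langle N(\varphi,P_{11})+N(\overline\varphi,P_{20}),\varphi^*\rangle\to-\ell$.

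Finally, (\ref{split}) holds with
\[
F_0(\rho):=\sum_{k\ge1}Q_{kk}\,\rho^{2k},\qquad F_1(\zeta):=\sum_{j\ne k,\;j+k\ge2}\Psi((j-k)\omega)Q_{jk}\,\zeta^j\overline\zeta^{\,k}.
\]
The first term in (\ref{split}) lies in $X_0$ and the second in $L^2\cap L^4_\sigma$, again by Corollary \ref{osc}. So $P(\zeta)\in X_0$. \eop

Next we fix the frequency $\omega$. For $(\tau,\omega)$ near $(\tau_0,\omega_0)$ and $s$ in a fixed interval $[0,s_1]$, we have $-\RE G'(s)/c\in[1/2,2]$. If $\mu/c\le0$, we take $\omega:=\IM\lambda$.

If $\mu/c>0$, the function $\RE G$ has exactly one zero $s(\omega)\in(0,s_1)$. This zero is continuous in $\omega$, and $c\,s(\omega)/\mu\to1$ for $(\tau,\omega)\to(\tau_0,\omega_0)$. Since $\IM G(s(\omega))=\IM\lambda-\omega+O(|\mu|)$, the intermediate value theorem yields $\omega=\omega_\tau$ with $|\omega-\IM\lambda|\le C|\mu|$ and $G(s(\omega))=0$. We put $\varepsilon:=s(\omega)^{1/2}$. By (\ref{Peq}),
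\begin{equation}\label{per}
u_\tau(t):=P(\varepsilon e^{i\omega t})
\end{equation}
then solves (\ref{eq}).

In both cases $|\lambda-i\omega|\le C|\mu|$. For small $\rho\geq0$, the function $f(\rho):=\rho\,\RE G(\rho^2)$ satisfies
\begin{eqnarray}
f(\rho)&=&\rho\,(\mu-c\,b_1(\rho)\,\rho^2),\label{f1}\\
f(\rho)&=&-c\,b_2(\rho)\,\rho\,(\rho^2-\varepsilon^2)\qquad\mbox{if }\mu/c>0,\label{f2}
\end{eqnarray}
with $b_1(\rho),b_2(\rho)\in[1/2,2]$.

The map $p(\zeta):=\langle P(\zeta),\varphi^*\rangle=\zeta+O(|\zeta|^2)$ is a diffeomorphism near $0$. Thus every small real $u\in X$ can be written uniquely as
\[
u=P(\zeta)+y,\qquad\Pi y=0,
\]
and the correspondence between $u$ and $(\zeta,y)$ is bi-Lipschitz, uniformly in $\tau$. Along a small solution, $\zeta$ is of class $C^1$. We put
\[
\rho:=|\zeta|,\qquad\eta:=\zeta'-i\omega\zeta .
\]
Then $\rho$ is locally Lipschitz, $|\rho'|\le|\eta|$, and
\begin{equation}\label{rho}
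|\rho'-f(\rho)|\le|\eta-g(\zeta)|\qquad\mbox{wherever }\rho>0 .
\end{equation}

The next theorem has two versions, which we state and prove together. In the {\it finite version}, $u$ is a solution on $[0,T]$, and we put $\sn{h}:=\sup_{[0,T]}|h|$ and $I:=\|y(0)\|_X$. In the {\it asymptotic version}, $u$ is global, and we put $\sn h:=\limsup_{t\to\infty}|h(t)|$ and $I:=0$.

\begin{theorem}\label{amp}
Let $\rho_*=0$, or let $\mu/c>0$ and $\rho_*=\varepsilon$. Put
\[
M:=\sn{\,\|u\|_X}+\rho_*,\qquad\Theta:=\sn{\rho-\rho_*}.
\]
For every $\kappa\in(0,1)$ there is $\delta_\kappa>0$ such that, if $|\tau-\tau_0|\le\delta_\kappa$ and $\sup_t\|u(t)\|_X\le\delta_\kappa$, then
\begin{eqnarray}
\sn{\,\|y\|_X}&\le&C\,(I+M\Theta),\label{A1}\\
\sn{\eta-g(\zeta)}&\le&\kappa\,(|\mu|+M^2)\,\Theta+C\,M\,I.\label{A2}
\end{eqnarray}
The constant $C$ does not depend on $\kappa$ or $T$.
\end{theorem}

\pf Put $\gamma:=|\mu|+M^2$. Both $M$ and $\gamma$ tend to $0$ with $\delta_\kappa$. Subtracting (\ref{Peq}) from (\ref{eq}), we get
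\begin{equation}\label{yeq}
y'+\LL y=N(u,u)-N(P,P)+g\,\varphi+\overline g\,\overline\varphi-DP(\zeta)[\eta].
\end{equation}
Pairing with $\varphi^*$ gives $Dp(\zeta)[\eta]=g+\langle N(u,u)-N(P,P),\varphi^*\rangle$. Since $Dp(\zeta)=1+O(|\zeta|)$, it follows from (\ref{bil}) that
\begin{equation}\label{eta}
|\eta-g|\le C\|u\|_X\big(|g|+\|y\|_4\big).
\end{equation}
We also have
\begin{equation}\label{g}
\sn g\le C\gamma\,\Theta .
\end{equation}
For $\rho_*=0$ this is due to $|G(\rho^2)|\le C(|\mu|+\rho^2)$, and for $\rho_*=\varepsilon$ to $|G(\rho^2)|\le C|\rho^2-\varepsilon^2|$.

Now apply $1-\Pi$ to (\ref{yeq}), and abbreviate $W(\rho):=R(0)F_0(\rho)$. This term of (\ref{split}) does not depend on the argument of $\zeta$, so its derivative in the direction $\eta$ equals its derivative in the direction $\zeta'$. We obtain
\[
y'+\widetilde\LL y=\Pdiv H-\frac{d}{dt}W(\rho),\qquad H:=Q(u,u)-Q(P,P)-DF_1(\zeta)[\eta],
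\]
where
\begin{equation}\label{H}
\|H\|_Y\le C\|u\|_X\big(\|y\|_X+|\eta|\big).
\end{equation}
At this point the faster decay of the oscillating harmonics has been used: it allows their variation to be included in $H$. As $\widetilde\LL W=\Pdiv F_0$, for any small constant $a\ge0$ the function $y_a:=y+W(\rho)-W(a)$ solves
\begin{equation}\label{ya}
y_a'+\widetilde\LL y_a=\Pdiv\big(H+F_0(\rho)-F_0(a)\big),\qquad y_a(0)\in X_0 .
\end{equation}
Moreover
\begin{equation}\label{F0}
\|W(\rho)-W(a)\|_X+\|F_0(\rho)-F_0(a)\|_Y\le C(\rho+a)\,|\rho-a| .
\end{equation}

First take $a=\rho_*$. By Theorem \ref{lin}, (\ref{H}) and (\ref{F0}),
\[
\sn{\,\|y\|_X}\le C\big(I+M\Theta+M\sn{\,\|y\|_X}+M\sn\eta\big).
\]
By (\ref{eta}) and (\ref{g}), $\sn\eta\le C(\gamma\Theta+M\sn{\,\|y\|_X})$. For small $M$ we may absorb the terms containing $y$. This proves (\ref{A1}), and also
\begin{equation}\label{eta2}
\sn\eta\le C(\gamma\Theta+MI),\qquad\sn{\,\|H\|_Y}\le CM\big(I+(M+\gamma)\Theta\big).
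\end{equation}

Inserting (\ref{A1}) into (\ref{eta}) would give (\ref{A2}) only with a large constant in place of $\kappa$. To improve the bound in $L^4$, take $a=\rho(0)$ in (\ref{ya}), and set $\rho(t):=\rho(0)$ for $t<0$. Since $W=\int_0^\infty\widetilde Z(s)F_0\,ds$, Theorem \ref{lin} yields
\begin{equation}\label{mem}
y(t)=S(t)y(0)+(\widetilde Z*H)(t)+\int_0^\infty\widetilde Z(s)\,\big[F_0(\rho(t-s))-F_0(\rho(t))\big]\,ds .
\end{equation}
For fixed $s$ we have $\sn{\rho(\cdot-s)-\rho}\le\min\{s\sn\eta,\,2\Theta\}$. Put
\[
k(L):=\sup_{\tau\in J}\int_L^\infty\|\widetilde Z(s)\|_{Y\to L^4}\,ds .
\]
Then $k(L)\to0$ for $L\to\infty$, because $\widetilde Z$ ranges over a compact subset of $L^1$. Split the last integral in (\ref{mem}) at $s=L\ge1$, and use Fatou's lemma in the asymptotic version. Its $L^4$-norm contributes at most $CM(L\sn\eta+k(L)\Theta)$. With (\ref{eta2}) we arrive at
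\[
\sn{\,\|y\|_4}\le C(1+LM^2)\,I+CM\Theta\,\big(M+L\gamma+k(L)\big).
\]
Together with (\ref{eta}) and (\ref{g}) this gives
\[
\sn{\eta-g}\le C(1+LM^2)\,MI+C\gamma\Theta\,\big(M+L\gamma+k(L)\big).
\]
Choose $L$ with $Ck(L)\le\kappa/2$. Then choose $\delta_\kappa$ so small that $LM^2\le1$ and $C(M+L\gamma)\le\kappa/2$. \eop

\section{Proof of Theorems \ref{exist} -- \ref{sub} and Corollary \ref{exch}.}

The constants $C$ and $c_1$ below do not depend on $\kappa$. We fix $\kappa$ so small that each term $C\kappa$ is dominated by the term $c_1$ with which it is compared. All solutions considered will be so small that Theorem \ref{amp} applies. We record its two cases.

Let $\rho_*=0$ and $m:=\sn\rho$. By (\ref{A1}), $M\le C(m+I+Mm)$, so $M\le C(m+I)$. If $I=0$, we thus have
\begin{equation}\label{B0}
\sn{\,\|u\|_X}\le Cm,\qquad\sn{\eta-g}\le C\kappa\,(|\mu|+m^2)\,m .
\end{equation}

Let $\rho_*=\varepsilon$. If $M\le C\varepsilon$ and $\rho\in[\varepsilon/4,2\varepsilon]$, then by (\ref{f2}), (\ref{rho}) and (\ref{A2}),
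\begin{equation}\label{B1}
(\rho-\varepsilon)'=-c\,a(t)\,(\rho-\varepsilon)+e(t),\qquad a(t)\ge c_1\varepsilon^2,\qquad\sn e\le C\kappa\,\varepsilon^2\Theta+C\varepsilon I .
\end{equation}

\medskip\noindent{\bf Proof of Theorem \ref{exist}:}
The solution (\ref{per}) has the required properties. Its period is minimal because $p$ is injective.

Let $u\ne0$ be a small steady or periodic solution. We use the asymptotic version of Theorem \ref{amp}, in which $\sn{\;}$ is now the maximum over a period. By (\ref{B0}) we have $m>0$, and at a maximum of $\rho$ we find $|f(m)|\le C\kappa(|\mu|+m^2)m$. In view of (\ref{f1}), this is impossible if $\mu/c\le0$. If $\mu/c>0$, it implies $3\varepsilon/4<m<2\varepsilon$ by (\ref{f2}).

The error in (\ref{rho}) is then at most $C\kappa\varepsilon^3$, whereas $|f|\ge c_1\varepsilon^3$ on $[\varepsilon/4,\varepsilon/2]$. So $\rho$ can cross a level in this interval in one direction only. By periodicity, $\rho\ge\varepsilon/2$ everywhere. At a maximum of $|\rho-\varepsilon|$, (\ref{B1}) gives $c_1\Theta\le C\kappa\Theta$, so $\Theta=0$. Now (\ref{A1}) and (\ref{eta2}) yield $y=0$ and $\eta=0$. Thus $u$ is a translate of $u_\tau$. \eop

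\noindent{\bf Proof of Theorem \ref{super}:}
{\it Step 1: global existence.} Let $r>0$ be small, with $\mu\le c\,r^2/4$ and $\|u_0\|_X\le\kappa r^2$. By (\ref{f1}),
\begin{equation}\label{neg}
f(r)\le-c_1(|\mu|+r^2)\,r .
\end{equation}
Consider an interval $[0,T]$ on which $\rho\le r$ and $\|y\|_X\le r$. The finite version of Theorem \ref{amp}, with $\rho_*=0$, gives
\[
\|y\|_X\le Cr^2\le r/2,\qquad|\eta-g|\le C\kappa\,(|\mu|+r^2)\,r .
\]
By (\ref{rho}) and (\ref{neg}), $\rho$ cannot reach the value $r$. By continuity these bounds persist as long as the solution exists, so the solution is global. Taking $r^2=\max\{\|u_0\|_X/\kappa,\,4\mu/c\}$, we obtain (\ref{trap}).

{\it Step 2: proof of (a) and (b).} Put $m:=\limsup\rho$. If $m=0$, then $\|u(t)\|_X\to0$ by (\ref{B0}). Suppose $m>0$. Then for large $t$,
\begin{equation}\label{late}
|\rho'-f(\rho)|\le C\kappa\,(|\mu|+m^2)\,m\qquad\mbox{wherever }\rho>0 .
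\end{equation}
If $\mu\le0$, or if $\mu>0$ and $m\ge2\varepsilon$, then $f\le-c_1(|\mu|+m^2)m$ on $[3m/4,2m]$. In that case $\rho\le3m/4$ for large $t$, contrary to the definition of $m$. This proves (a), and leaves the case $\mu>0$, $m<2\varepsilon$.

In this case the right-hand side of (\ref{late}) is at most $C\kappa\varepsilon^2m$, while $f\ge c_1\varepsilon^2m$ on $[m/4,\varepsilon/2]$. There are arbitrarily large times at which $\rho>m/4$. After such a time $\rho$ reaches $[\varepsilon/2,\infty)$ and stays there. So (\ref{B1}) holds for large $t$, with $I=0$. Integrating it, we get
\[
\Theta=\limsup_{t\to\infty}|\rho(t)-\varepsilon|\le C\kappa\,\Theta,
\]
hence $\Theta=0$. By (\ref{A1}) and (\ref{eta2}), $\|y(t)\|_X\to0$ and $\eta(t)\to0$. Write $\zeta=\rho\,e^{i\omega(t+\theta(t))}$ for large $t$. Then $\omega\theta'=\IM(\eta/\zeta)\to0$, and (\ref{conv}) follows.

{\it Step 3: proof of (c).} Put $d:=\dist(u_0,\OO)$, so that $|\rho(0)-\varepsilon|+\|y(0)\|_X\le Cd$. On an interval $[0,T]$ where $|\rho-\varepsilon|\le\varepsilon/2$ and $\|y\|_X\le\varepsilon$, integration of (\ref{B1}) gives $\Theta\le Cd+C\kappa\Theta+Cd/\varepsilon$. With (\ref{A1}) we conclude that
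\[
|\rho-\varepsilon|\le Cd/\varepsilon,\qquad\|y\|_X\le Cd .
\]
If $d/\varepsilon^2$ is small enough, these bounds are stronger than the assumed ones, so they hold for all $t$. This proves the estimate in (c). It also excludes the first alternative in (b).

{\it Step 4: proof of (d).} Openness follows from (c) and continuous dependence on the data. Suppose density fails. By (b), there is then a nonempty open subset of $\mathfrak B$ whose solutions all tend to $0$. Let $\beta>0$ be small compared with $\mu$. By Baire's theorem there are $n\in\mathbb N$ and a smaller nonempty open set $\mathfrak U$ whose solutions satisfy $\|u(t)\|_X\le\beta$ for all $t\ge n$.

The difference $h=u-\widetilde u$ of two such solutions obeys $h'+\LL h=N(u+\widetilde u,h)$. Put $\Sigma:=\sup_{t\ge n+1}\|h(t)\|_X$. The function $z:=\langle h,\varphi^*\rangle$ is bounded, and $|z'-\lambda z|\le C\beta\Sigma$ for $t\ge n+1$. As $\mu>0$, integration from $t=\infty$ gives $|z|\le C\beta\Sigma/\mu$ there. By (\ref{linsup}), $\|(1-\Pi)h\|_X\le C(\|h(n+1)\|_X+\beta\Sigma)$. Therefore $\Sigma\le C\|h(n+1)\|_X$, and
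\begin{equation}\label{cone}
|\langle h(n+1),\varphi^*\rangle|\le C\beta\mu^{-1}\,\|h(n+1)\|_X .
\end{equation}

Choose $u_0\in\mathfrak U\cap C^\infty_{0,\sigma}$. The corresponding solution is the usual strong solution with values in $D_2$, which persists since $\|u\|_4$ is bounded. So $U_\tau+u$ is bounded on $\Omega\times[0,n+1]$. Differentiating with respect to the data, we see that (\ref{cone}) holds for every real solution of
\begin{equation}\label{var}
h'+\LL h=2N(u,h)
\end{equation}
with $h(0)\in C^\infty_{0,\sigma}$.

In reversed time, the transpose of (\ref{var}) has the form $\psi'-\PP\Delta\psi=b$ with $\|b\|_2\le C(u)\|\nabla\psi\|_2$. For such equations a solution that vanishes at the final time vanishes identically \cite{BT}. Hence the values $h(n)$ are dense in the real space $L^2_\sigma$. By parabolic smoothing, the map $h(n)\mapsto h(n+1)$ is bounded from $L^2_\sigma$ to $W^{1,2}_0\cap L^2_\sigma\subset X$. Thus (\ref{cone}) also holds for the solution of (\ref{var}) on $[n,n+1]$ with $h(n)=2\,\RE\varphi$. For this solution, (\ref{Z1}) gives
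\[
\|h(n+1)-2\,\RE(e^\lambda\varphi)\|_X\le C\beta .
\]
So the left-hand side of (\ref{cone}) is at least $1/2$, and the right-hand side is at most $C\beta/\mu$. For small $\beta$ this is a contradiction. \eop

\noindent{\bf Proof of Theorem \ref{sub}:}
Let $\mu<0$. By (\ref{f2}), inequality (\ref{neg}) holds for all $r\le\varepsilon/2$. Step 1 above, applied with such $r$, proves stability of $0$. The argument at the beginning of Step 2 then shows that $m=0$.

To see that $\OO$ is unstable, take $u_0=P(\zeta_0)$ with $\varepsilon<|\zeta_0|<2\varepsilon$. Then $I=0$. Consider $T\ge0$ such that, on $[0,T]$, the function $\rho$ is nondecreasing, $\rho\le2\varepsilon$ and $\|y\|_X\le\varepsilon$. Then $\Theta=\rho(T)-\varepsilon$, and (\ref{A1}) gives $\|y\|_X\le C\varepsilon^2$. Since $c<0$, (\ref{B1}) yields
\[
\rho'(T)\ge c_1\varepsilon^2\,(\rho(T)-\varepsilon)>0 .
\]
So $\rho$ keeps increasing and reaches $2\varepsilon$ in finite time. At that time $\dist(u,\OO)\ge\varepsilon/C$. As $|\zeta_0|$ may be arbitrarily close to $\varepsilon$, the claim follows.

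Let $\mu\ge0$, and take $u_0=P(\zeta_0)$ with $\zeta_0\ne0$ arbitrarily small. As long as $\rho$ is nondecreasing and lies below a fixed small number, (\ref{f1}) and the finite version of (\ref{B0}) keep $u$ small and give $\rho'\ge c_1(\mu+\rho^2)\rho$. So $\rho$ reaches that number, and $0$ is unstable. \eop

\noindent{\bf Proof of Corollary \ref{exch}:}
By Theorem \ref{exist}, the periodic flows exist for $\tau>\tau_0$ if $c>0$, and for $\tau<\tau_0$ if $c<0$. Apply Theorem \ref{super} in the first case and Theorem \ref{sub} in the second. \eop

\begin{thebibliography}{99}

\bibitem{As} Asami, Y., Weighted $L^q$-$L^r$ estimates of a generalized Oseen evolution operator in exterior domains, with applications to the Navier-Stokes flow past a rigid body, arXiv:2611.00649.

\bibitem{Ba} Babenko, K. I., On periodic solutions of the problem of flow of a viscous fluid around a body, Soviet Math. Dokl. 25 (1982).

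\bibitem{BT} Bardos, C., Tartar, L., Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines, Arch. Ration. Mech. Anal. 50 (1973), 10--25.

\bibitem{BSZ} Beck, M., Sandstede, B., Zumbrun, K., Nonlinear stability of time-periodic viscous shocks, Arch. Ration. Mech. Anal. 196 (2010), 1011--1076.

\bibitem{BM} Borchers, W., Miyakawa, T., Algebraic $L^2$ decay for Navier-Stokes flows in exterior domains, Acta Math. 165 (1990), 189--227.

\bibitem{BKSS} Brand, T., Kunze, M., Schneider, G., Seelbach, T., Hopf bifurcation and exchange of stability in diffusive media, Arch. Ration. Mech. Anal. 171 (2004), 263--296.

\bibitem{DKN} Deuring, P., Kra\v cmar, S., Ne\v casov\'a, \v S., Asymptotic structure of viscous incompressible flow around a rotating body, with nonvanishing flow field at infinity, arXiv:1511.04378.

\bibitem{DN} Deuring, P., Neustupa, J., An eigenvalue criterion for stability of a steady Navier-Stokes flow in $\R^3$, J. Math. Fluid Mech. 12 (2010), 202--242.

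\bibitem{FN} Farwig, R., Neustupa, J., On the spectrum of an Oseen-type operator arising from flow past a rotating body, Integral Equations Operator Theory 62 (2008), 169--189.

\bibitem{Ga1} Galdi, G. P., An introduction to the mathematical theory of the Navier-Stokes equations. Steady-state problems, 2nd ed., Springer, New York, 2011.

\bibitem{Ga2} Galdi, G. P., A time-periodic bifurcation theorem and its application to Navier-Stokes flow past an obstacle, RIMS K\^oky\^uroku, Kyoto, 2015.

\bibitem{Ga3} Galdi, G. P., On bifurcating time-periodic flow of a Navier-Stokes liquid past a cylinder, Arch. Ration. Mech. Anal. 222 (2016), 285--315.

\bibitem{GK} Galdi, G. P., Kyed, M., Time-periodic flow of a viscous liquid past a body, in: Partial differential equations in fluid mechanics, London Math. Soc. Lecture Note Ser. 452, 2018.

\bibitem{GS} Giga, Y., Sohr, H., On the Stokes operator in exterior domains, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 36 (1989), 103--130.

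\bibitem{Hi} Hishida, T., Decay estimates of gradient of a generalized Oseen evolution operator arising from time-dependent rigid motions in exterior domains, Arch. Ration. Mech. Anal. 238 (2020), 215--254.

\bibitem{HM} Hishida, T., Maremonti, P., Navier-Stokes flow past a rigid body: attainability of steady solutions as limits of unsteady weak solutions, starting and landing cases, arXiv:1704.00452.

\bibitem{Io} Iooss, G., Existence et stabilit\'e de la solution p\'eriodique secondaire intervenant dans les probl\`emes d'\'evolution du type Navier-Stokes, Arch. Ration. Mech. Anal. 47 (1972), 301--329.

\bibitem{JS} Joseph, D. D., Sattinger, D. H., Bifurcating time periodic solutions and their stability, Arch. Ration. Mech. Anal. 45 (1972), 79--109.

\bibitem{KS} Kobayashi, T., Shibata, Y., On the Oseen equation in the three dimensional exterior domains, Math. Ann. 310 (1998), 1--45.

\bibitem{La} Landau, L. D., On the problem of turbulence, Dokl. Akad. Nauk SSSR 44 (1944).

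\bibitem{MSU} Melcher, A., Schneider, G., Uecker, H., A Hopf-bifurcation theorem for the vorticity formulation of the Navier-Stokes equations in $\R^3$, Comm. Partial Differential Equations 33 (2008), 772--783.

\bibitem{Ne} Neustupa, J., A spectral criterion for stability of a steady viscous incompressible flow past an obstacle, J. Math. Fluid Mech. 18 (2016), 133--156.

\bibitem{Pr} Pr\"uss, J., Evolutionary integral equations and applications, Birkh\"auser, Basel, 1993.

\bibitem{Sa1} Sazonov, L. I., The onset of auto-oscillations in a flow, Siberian Math. J. 35 (1994).

\bibitem{Sa2} Sazonov, L. I., Justification of the linearization method in the flow problem, Russian Acad. Sci. Izv. Math. 45 (1995).

\bibitem{Sa3} Sazonov, L. I., On the stability of periodic solutions of the Navier-Stokes system in a three-dimensional exterior domain, Izv. Math. 67 (2003).

\bibitem{TLP} Thompson, M. C., Leweke, T., Provansal, M., Kinematics and dynamics of sphere wake transition, J. Fluids Struct. 15 (2001), 575--585.

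\bibitem{Ya} Yamazaki, M., The Navier-Stokes equations in the weak-$L^n$ space with time-dependent external force, Math. Ann. 317 (2000), 635--675.

\bibitem{Yu} Yudovich, V. I., The onset of auto-oscillations in a fluid, J. Appl. Math. Mech. 35 (1971).

\end{thebibliography}

\end{document}
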